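\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\bM}{\mathbf M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\Pu}{\mathcal P^u}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\Wl}{W^u_{\mathrm{loc}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\WF}{\operatorname{WF}_h}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Waves and partially hyperbolic trapping]{Exponential Local Energy Decay with Partially Hyperbolic Trapping}
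\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study waves on asymptotically Euclidean manifolds whose trapped set is only partially hyperbolic. If the strong unstable leaves are curves and none of them is entirely trapped, we prove exponential local energy decay with no pressure condition, and we find the exact rate for every small loss of derivatives. For leaves of any dimension, negativity of the pressure along the leaves suffices. Examples show that neither the condition on the leaves nor domination can be dropped.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the decay of waves when the geodesic flow has a trapped set which need not be hyperbolic, smooth, or thin. Let $(X,g)$ be a connected Riemannian manifold without boundary, of odd dimension $n\ge3$, which outside a compact set is a finite union of copies of $\R^n\setminus B(0,R_0)$. We keep the two standing assumptions of Christianson \cite{Ch}. First, on each end the coefficients of $\Delta$ extend holomorphically to a complex conic neighbourhood and tend to the Euclidean ones at infinity, as in \cite[(3.7)--(3.9)]{NZ1}. Second,
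\[
R(\lambda)=(-\Delta-\lambda^2)^{-1}:L^2_{\mathrm{comp}}\to L^2_{\mathrm{loc}},\qquad \Im\lambda>0,
\]
continues holomorphically to a neighbourhood of $\R$. Both are automatic if the ends are exactly Euclidean. Let $\gamma_0\ge0$ be the supremum of the $\gamma$ for which $R(\lambda)$ continues holomorphically to $\Im\lambda>-\gamma$.

Let $u$ solve
\[
(\partial_t^2-\Delta)u=0,\qquad u(0)=u_0\in C_c^\infty(X),\qquad \partial_tu(0)=u_1\in C_c^\infty(X).
\]
Its {\it local energy} is $E_\chi(t)=\frac12(\|\chi\partial_tu\|_{L^2}^2+\|\chi u\|_{H^1}^2)$, where $\chi\in C_c^\infty(X)$. For $s>0$, let $\gamma(s)$ be the supremum of the $\gamma$ for which
\begin{equation}\label{decay}
E_\chi(t)\le Ce^{-2\gamma t}\big(\|u_0\|_{H^{1+s}}^2+\|u_1\|_{H^s}^2\big),\qquad t\ge0,
\end{equation}
holds for all $\chi$, with $C$ depending only on $\gamma$, $s$, $\chi$ and a compact set supporting the data.

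For arbitrary trapping one has only logarithmic decay, by work of Burq \cite{Bu}. Ikawa \cite{Ik} obtained exponential decay outside several well separated convex obstacles. For a hyperbolic trapped set with topological pressure $P(1/2)<0$, \cite[Theorem 1]{Ch} gives \eqref{decay} with $(t^{-1}\log(2+t))^{2s/(3n+\epsilon)}$ in place of the exponential. The resolvent bound of Nonnenmacher--Zworski \cite{NZ2} improves this to $\gamma(s)\ge\min(\gamma_0,|P(1/2)|,2s|P(1/2)|/n)$. There are similar bounds when the trapped set is a smooth symplectic normally hyperbolic manifold \cite{WZ,NZ3}. The fractal uncertainty principle of Dyatlov--Zahl \cite{DZa} and Bourgain--Dyatlov \cite{BD} removes the pressure condition for hyperbolic trapped sets in several two-dimensional settings \cite{BD,Va,Ta}. Its extension by Cohen \cite{Co} is used for certain locally symmetric spaces of higher dimension; see \cite{Ta,JZZ}, and also \cite{Cu}. All these exponential estimates use hyperbolicity in every direction transverse to the flow, or to a smooth trapped manifold.

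We use only the most unstable directions. Let $\varphi^t$ be the Hamilton flow of $p=|\xi|_g^2/2$, and let $K\subset S^*X$ be the set of points with bounded orbit, assumed nonempty. We call $K$ {\it partially hyperbolic of rank} $k\ge1$ if there is a continuous invariant splitting
\[
T_\rho(T^*X)=E^u_\rho\oplus E^c_\rho\oplus E^s_\rho\quad(\rho\in K),\qquad \dim E^u=\dim E^s=k,\qquad H_p\in E^c,
\]
which is dominated: for some $C,c>0$, all $t\ge0$ and all unit vectors $v^*\in E^*_\rho$,
\[
|d\varphi^tv^s|\le Ce^{-ct}|d\varphi^tv^c|,\qquad |d\varphi^tv^c|\le Ce^{-ct}|d\varphi^tv^u|.
\]
Nothing else is assumed about the dynamics along $E^c$. Each $\rho\in K$ lies on a strong unstable leaf $W^u(\rho)$ tangent to $E^u_\rho$ \cite{HPS}. We write $\Wl(\rho)$ for the disc of a fixed small radius about $\rho$ in this leaf. With $J_t(\rho)=|\det (d\varphi^t|_{E^u_\rho})|$, put
\[
\Lambda=\lim_{t\to\infty}\frac1t\min_K\log J_t,\qquad
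\Pu=\lim_{\delta\to0}\limsup_{t\to\infty}\frac1t\log\sup_{\rho,S}\sum_{y\in S}J_t(y)^{-1/2},
\]
where $\rho\in K$ and $S$ runs over the $(t,\delta)$-separated subsets of $K\cap\Wl(\rho)$. The number $\Pu$ is a version of the unstable pressure of Hu--Wu--Zhu \cite{HWZ}. It does not count orbits which separate along $E^c$.

\begin{theorem}\label{main}
Let $K$ be partially hyperbolic of rank $k$.

{\rm(a)} If $k=1$ and $K$ contains no entire leaf $W^u(\rho)$, then the local energy decays exponentially for every $s>0$, and there is $s_0>0$ such that
\[
\gamma(s)=\Lambda s,\qquad 0<s\le s_0 .
\]

{\rm(b)} If $k$ is arbitrary and $\Pu<0$, then for every $s>0$
\[
\gamma(s)\ge\min\big(\gamma_0,\ |\Pu|,\ 2s|\Pu|/k\big)>0 .
\]
\end{theorem}

\begin{remark}
A hyperbolic trapped set is partially hyperbolic of rank $n-1$, with $\Pu\le P(1/2)$. So (b) contains \cite[Theorem 1]{Ch}. It also gives the rate from \cite{NZ2} with $n$ replaced by $n-1$, an improvement anticipated there. If local leaves meet $K$ in single points, then $|\Pu|=\Lambda/2$, the width of the strip in \cite{NZ3}. Part (a) assumes neither hyperbolicity nor a pressure condition.
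\end{remark}

The decay comes from the following resolvent estimate.

\begin{theorem}\label{res}
In case {\rm(a)} let $\kappa=1/\Lambda$, and let $b>0$ be a sufficiently small constant depending on the flow. In case {\rm(b)} let $b=|\Pu|$ and $\kappa=k/(2b)$. For $0\le\gamma<b$, $\epsilon>0$ and $\chi\in C_c^\infty(X)$ there is $C$ such that $R(\lambda)$ has no poles in $\{|\Re\lambda|\ge C,\ -\gamma\le\Im\lambda\le0\}$, and in this set
\[
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le C|\lambda|^{-1+(\kappa+\epsilon)\gamma}\log|\lambda| .
\]
\end{theorem}

One might hope to delete the condition on leaves from (a). One might also hope to replace the hypotheses of (b) by the pressure condition alone, in the form $\sup_\mu(h_\mu-\frac12\sum\lambda_i^+(\mu))<0$, where $h_\mu$ is the entropy and $\lambda_i^+(\mu)$ are the positive Lyapunov exponents of an invariant measure on $K$. Parts (ii) and (iii) of the next theorem show that both statements are false.

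\begin{theorem}\label{ex}
There are metrics on $\R^n$, Euclidean outside a compact set, of each of the following kinds.

{\rm(i)} For $n\ge3$ and any $\delta\in(0,1)$: the set $K$ satisfies the hypothesis of Theorem \ref{main}{\rm(a)}, is not hyperbolic, and has $\Pu=\delta-\frac12$.

{\rm(ii)} For $n\ge5$: the set $K$ is partially hyperbolic of rank one, and \eqref{decay} fails for all $\gamma,s>0$.

{\rm(iii)} For $n\ge5$: every invariant probability measure on $K$ has zero entropy and a Lyapunov exponent equal to $1$, and \eqref{decay} fails for all $\gamma,s>0$.
\end{theorem}

\begin{remark}
We do not remove the pressure condition when $k\ge2$. In particular we do not settle the conjecture \cite[Conjecture 3]{Zw} that every hyperbolic trapped set has a spectral gap.
\end{remark}

\begin{remark}
Several ideas in the proofs are borrowed. Weights and linearization at the scale $h^{1/2}$, with the central directions handled by unitarity, come from \cite{SZ,NZ3,FT}. Dyatlov--J\'ez\'equel \cite{DJ} applied the one-dimensional uncertainty principle along the fastest direction of a linear map. The proof that $\gamma(s)\le\Lambda s$ follows the idea of Dyatlov--Waters \cite{DW}, and example (iii) is suggested by the separatrix modes of \cite{CP}. Our weights are defined recursively along pseudo-orbits that may jump along $E^c$. For this reason they need no regularity, and no central foliation is required.
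\end{remark}

\section{Proof of Theorem \ref{res}}
Put $P=-h^2\Delta/2$ and $U(t)=e^{-itP/h}$. We use the semiclassical calculus of \cite[Appendix E]{DZ}. The theorem will follow from an estimate for the propagator cut off near $K$.

\begin{proposition}\label{prop}
For every $\epsilon>0$ there are $T>0$ and a neighbourhood $V$ of $K$ with the following property. Let $Q$ be a compactly supported pseudodifferential operator with principal symbol in $[0,1]$ and $\WF(Q)\Subset V$, and let $M=QU(T)Q$. Then for every $C_1$ and all small $h$,
\[
\|M^N\|\le C'h^{-\kappa b-\epsilon}e^{-(b-\epsilon)NT},\qquad 0\le N\le C_1\log(1/h).
\]
\end{proposition}

We choose first $T$ large, then two small numbers $r,\eta$, then $V$, and last $h$. Constants $C$ are independent of these choices, $C_T$ may depend on $T$, and $C'$ may depend on everything except $h$ and $N$. A loss $C^N$ is harmless because $T$ is large.

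\medskip
{\bf The flow near $K$:} A dominated splitting is determined by its dimensions. The symplectic annihilators of $E^u\oplus E^c$, $E^u\oplus E^s$, $E^c\oplus E^s$ form such a splitting, so they equal $E^u$, $E^c$, $E^s$. For the same reason $(x,\xi)\mapsto(x,-\xi)$ exchanges $E^u$ and $E^s$. Hence our hypotheses also hold for the reversed flow, with the same $\Lambda$ and $\Pu$.

\begin{lemma}\label{ext}
For some $T_0>0$ and $\alpha\in(0,1)$, the splitting has an $\alpha$-H\"older extension to a neighbourhood of $K$ which is invariant under $d\varphi^{T_0}$ near $K$, with $E^u,E^s$ isotropic and $E^c$ the annihilator of $E^u\oplus E^s$.
\end{lemma}

\begin{proof}
Take a smooth field of isotropic $k$-planes near $K$ that is uniformly close to $E^u$ on $K$. The fibrewise exponential map identifies nearby isotropic planes with a ball bundle in a smooth vector bundle. By domination, for large $T_0$ the map $d\varphi^{T_0}$ sends these balls into one another with Lipschitz constant at most $1/2$, over a neighbourhood of $K$. Let $0\le\psi\le1$ be a cutoff equal to $1$ near $K$, with small support. Then $\sigma\mapsto\psi\,(\varphi^{T_0})_*\sigma$ is a uniform contraction on continuous sections. It multiplies $\alpha$-H\"older constants by at most $\frac12C^\alpha$ and adds a constant, so its fixed point is H\"older for small $\alpha$. The fixed point is invariant where $\psi=1$, and equals $E^u$ on $K$ by uniqueness. Treat $E^s$ in the same way and define $E^c$ as the annihilator.
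\end{proof}

Embed a neighbourhood of $K$ in some $\R^d$ and use the induced metric. Let $\Pi_z:\R^d\to E^u_z$ be the projection along $E^c_z\oplus E^s_z$ and the normal space. Take $T\in T_0\mathbb N$, and put $F=\varphi^T$ and $J(z)=|\det(dF|_{E^u_z})|$. Let $m(z)$ be the least singular value of $dF|_{E^u_z}$. For large $T$, on a neighbourhood $V_1$ of $K$ depending on $T$, the splitting is $dF$-invariant and
\[
m\ge16,\qquad \|dF|_{E^c\oplus E^s}\|\le m/16 .
\]
We arrange the same for $F^{-1}$. Fix $\theta\in(0,1)$ with $(m/2)^\theta\ge m/4$ on $V_1$. Put $\eta'=2\eta/(1-\theta)$, where $\eta>0$ is so small that $\eta'\le\alpha/8$.

A {\it step} is a pair $z,z'\in V_1$ with $|z'-Fz|\le h^{1/2-\eta}$. Its {\it defect} is
\[
e(z,z')=h^{-1/2}\Pi_z(F^{-1}z'-z)\in\R^d .
\]
A {\it chain} is a sequence of consecutive steps. For two points $z,\tilde z$ put
\[
\su=h^{-1/2}|\Pi_z(\tilde z-z)|,\qquad \sv=h^{-1/2}|(1-\Pi_z)(\tilde z-z)| .
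\]
We call the pair {\it aligned} if $\su\ge10$ and $\sv\le\su+h^{-2\eta}\su^\theta$. In that case
\begin{equation}\label{cone}
\sv\le2\max(\su,h^{-\eta'}),\qquad \su/C\le h^{-1/2}|\tilde z-z|\le3\max(\su,h^{-\eta'}).
\end{equation}

\begin{lemma}\label{pair}
The following hold if $r=r(T)$ and $h$ are small.

{\rm(i)} Let $z,\tilde z$ be aligned and $|\tilde z-z|\le r$. Let $(z,z')$ and $(\tilde z,\tilde z')$ be steps whose defects satisfy $|e-\tilde e|\le\su/10$. Then $z',\tilde z'$ are aligned and $\su'\ge8\su$. If $k=1$, then also
\begin{equation}\label{dist}
\Big|\frac{\su'}{J(z)\su}-1\Big|\le\frac{|e-\tilde e|}{\su}+C_T\big(|\tilde z-z|^\alpha+h^{\alpha/4}\big).
\end{equation}

{\rm(ii)} Consider a sequence of pairs of chains, with $h\to0$, lengths tending to infinity, and distance from $K$ tending uniformly to zero. Suppose that at every time the two chains are within distance $r$ and are either equal or aligned. If their final points converge to $y$ and $\tilde y$, then $\tilde y\in K\cap\Wl(y)$.
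\end{lemma}

\begin{proof}
Put $\delta=|\tilde z-z|+h^{1/2-\eta}$. Expand $F$ between $F^{-1}z'$ and $F^{-1}\tilde z'$, and use the invariance and H\"older continuity of the splitting. This gives
\begin{align*}
\Pi_{z'}(\tilde z'-z')&=dF(z)\big[\Pi_z(\tilde z-z)+h^{1/2}(\tilde e-e)\big]+O_T(\delta^{1+\alpha}),\\
\sv'&\le m\sv/16+C_Th^{-\eta}+C_Th^{-1/2}\delta^{1+\alpha}.
\end{align*}
Treating $\su\ge h^{-\eta'}$ and $\su<h^{-\eta'}$ separately in \eqref{cone}, we find
\[
h^{-1/2}\delta^{1+\alpha}\le C\su\big(|\tilde z-z|^\alpha+h^{\alpha/4}\big).
\]
This proves \eqref{dist}. It also shows that the terms in $\delta^{1+\alpha}$ contribute at most $\su/10$ to $\su'$ and $\sv'$. Hence $\su'\ge m\su/2$, and by the choice of $\theta$,
\[
\sv'\le\su'+\tfrac14h^{-2\eta}(\su')^\theta+C_Th^{-\eta}\le\su'+h^{-2\eta}(\su')^\theta .
\]
In (ii), the chains converge to the backward $F$-orbits of $y,\tilde y\in K$. By \eqref{cone}, the difference $w$ of these orbits satisfies $|w|\le r$ and $|(1-\Pi)w|\le2|\Pi w|$ at all negative times. This is the cone characterization of the local strong unstable manifold \cite[\S5]{HPS}.
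\end{proof}

{\bf Wave packets:} Choose finitely many coordinate cutoffs with $\sum\psi_i^2=1$ on a fixed compact neighbourhood of the projection of $V_1$. Changing $Q$ by $O(h^\infty)$, we may assume it is supported there. We identify functions with half-densities and put
\[
\cT u(i,z)=(2\pi h)^{-n/2}\la\psi_iu,g_z\ra ,
\]
where $g_z$ is the standard Gaussian coherent state at $z\in\R^{2n}$. With $\bM=\cT M\cT^*$ we have $M^N=\cT^*\bM^N\cT$ for $N\geq1$. We use the same letter for $(i,z)$ and for the corresponding point of $T^*X$.

Divide each copy of $\R^{2n}$ into cubes $B$ of side $h^{1/2-\eta/3}$. Keep the cubes lying within $h^{1/2-\eta/4}$ of the part of $\WF(Q)$ over $\operatorname{supp}\psi_i$, and call their union $Z$. Thus $Z$ lies in $V$. Let $B'$ be the set of points of $Z$ within $h^{1/2-\eta/4}$ of $F(B)$. The kernel of $\bM$ decays rapidly at the scale $h^{1/2}$ away from these supports and from the graph of $F$, so
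\[
\bM=\bM_0+O(h^\infty),\qquad \bM_0=\sum_B\one_{B'}\bM\one_B .
\]
It therefore suffices to estimate $\bM_0^N$. For small $h$, each point belongs to at most $C$ of the sets $B'$.

Let $z_B$ be the centre of $B$. At $z_B$ and $Fz_B$ choose symplectic bases which are adapted to the splitting, bounded by $C$, and orthonormal on $E^u$. In these bases
\[
dF(z_B)=A\oplus A^{-\top}\oplus A_c\ \text{ on }E^u\oplus E^s\oplus E^c,\qquad J_B:=|\det A|=J(z_B).
\]
If $k=1$ we take $A>0$. For $z\in B$ let $x,\xi\in\R^k$ be the $E^u$ and $E^s$ components of $h^{-1/2}(z-z_B)$, computed in the chart of $z$. For $z'\in B'$ define $x',\xi'$ from $h^{-1/2}(z'-Fz_B)$ in the same way. These coordinates are $O_T(h^{-\eta/3})$. Every pair in $B\times B'$ is a step, and as $h\to0$,
\begin{equation}\label{coord}
|e(z,z')|=|x-A^{-1}x'|+o(1),\qquad \su(z',\tilde z')=|x'-\tilde x'|+o(1)\quad(z',\tilde z'\in B').
\end{equation}
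Let $S_a\subset B$ and $S'_a\subset B'$, $a\in\Z^{2k}$, be the sets where the integer part of $(x,\xi)$, respectively $(x',\xi')$, equals $a$. If $k=1$, define $I_a\subset B$ and $I'_a\subset B'$ in the same way from $(x,\xi/A)$ and $(x'/A,\xi')$. None of these sets restricts the central variables.

A set $\Omega\subset\R$ is {\it $\nu$-porous on scales $l$ to $l'$} if every interval $I$ with $l\le|I|\le l'$ contains an open interval of length $\nu|I|$ disjoint from $\Omega$. We use the theorem of Bourgain--Dyatlov \cite{BD} in the following form (see \cite[\S2.4]{DJN}). For each $\nu>0$ there are $\beta,C>0$ such that the unitary $\hbar$-Fourier transform satisfies
\begin{equation}\label{fup}
\|\one_{\Omega'}\mathcal F_\hbar\one_\Omega\|_{L^2(\R)\to L^2(\R)}\le C\hbar^\beta
\end{equation}
whenever $\Omega,\Omega'$ have diameter at most $3$ and are $\nu$-porous on scales $\hbar^{2/3}$ to $1$.

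\begin{lemma}\label{model}
Let $L=d+1$, and let $\eta$ and $h$ be small. For $a=(x,\xi)$ and $a'=(x',\xi')$ in $\Z^{2k}$,
\begin{equation}\label{cell}
\|\one_{S'_{a'}}\bM\one_{S_a}\|\le CJ_B^{-1/2}\la x-A^{-1}x'\ra^{-L}\la\xi'-A^{-\top}\xi\ra^{-L}.
\end{equation}
If $k=1$, then
\begin{equation}\label{off}
\|\one_{I'_{a'}}\bM\one_{I_a}\|\le C\la a-a'\ra^{-10}.
\end{equation}
If moreover $\Omega,\Omega'$ are closed and $\nu$-porous on scales $A^{1/3}$ to $A$, and $T$ is large, then for some $\beta=\beta(\nu)\in(0,1/4]$,
\begin{equation}\label{gain}
\|\one_{I'_{a'}\cap\{x'\in\Omega'\}}\bM\one_{I_a\cap\{\xi\in\Omega\}}\|\le CA^{-\beta}.
\end{equation}
\end{lemma}

\begin{proof}
We may restrict $B'$ to one chart $i'$. We use the propagation theorem for coherent states over a fixed time \cite{CR,PU}. It says that, after translating $z_B$ and $Fz_B$ to the origin and rescaling by $h^{1/2}$, the operator $\psi_{i'}M\psi_i$ sends a Schwartz profile $f$ to $c\mu f+O_{L^2}(h^{1/2}\|f\|_*)$. Here $\mu$ is the metaplectic operator of $dF(z_B)$, the constant $c$ is independent of $f$, $|c|\le1$, and $\|\cdot\|_*$ is a fixed Schwartz seminorm. Apply this to Gaussians centred within $h^{-\eta}$ of the origin, and estimate the error in Hilbert--Schmidt norm. For small $\eta$ it follows that, up to unimodular multipliers and an error $O(h^{1/4})$, the operator $\one_{B'}\bM\one_B$ is a restriction of
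\begin{equation}\label{lin}
c\,\cB_{\phi'}(\cD_A\otimes\mu_c)\cB_\phi^*,\qquad \cD_Af(y)=J_B^{-1/2}f(A^{-1}y).
\end{equation}
Here $\mu_c$ is unitary, and $\cB_\phi$ is the isometric wave packet transform with window $\phi$ and Planck constant $1$. The windows $\phi,\phi'$ come from the change to the adapted bases, so they lie in a bounded subset of Schwartz space independent of $T$. For small $\eta$ the error is smaller than all three claimed bounds, and we need only treat \eqref{lin}.

Suppose first that both windows are the standard Gaussian $\phi_0$. Then \eqref{lin} is the tensor product of a contraction in the central variables with an operator whose kernel has modulus
\[
CJ_B^{-1/2}\Big|\int e^{i(A^{-\top}\xi-\xi')\cdot y}\phi_0(A^{-1}y+A^{-1}x'-x)\phi_0(y)\,dy\Big| .
\]
Since $\|A^{-1}\|\le1$, integration by parts gives \eqref{cell}. In general write $\cB_\phi=(\cB_\phi\cB_{\phi_0}^*)\cB_{\phi_0}$. The kernel of $\cB_\phi\cB_{\phi_0}^*$ decays rapidly off the diagonal, and convolution with a rapidly decaying sequence in $a$ or $a'$ preserves the bound \eqref{cell}.

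Now let $k=1$, and write $\Omega(\varrho)$ for the $\varrho$-neighbourhood of $\Omega$. Plancherel's theorem in the momentum variables gives
\begin{equation}\label{loc}
\|\one_{\{x\in\Omega\}}\cB_\phi(1-\one_{\Omega(\varrho)}(x))\|\le\|\phi\|_{L^2(|x|\ge\varrho)}\le C\varrho^{-10}.
\end{equation}
The same bound holds for $\one_{\{\xi\in\Omega\}}$ and the Fourier multiplier $\one_{\Omega(\varrho)}(D_x)$. The operator $\cD_A$ dilates supports by $A$ and Fourier supports by $1/A$, so \eqref{off} follows on taking $\varrho=|a-a'|/10$. For \eqref{gain} take $\varrho=A^{1/4}$. The sets $\Omega(\varrho),\Omega'(\varrho)$ are $\nu/2$-porous on the same scales. As a map from the Fourier side to the position side, $\cD_A$ has kernel $(2\pi A)^{-1/2}e^{ix'\xi/A}$. Divide both variables by $A$ and apply \eqref{fup} with $\hbar=1/A$.
\end{proof}

{\bf Proof of Proposition \ref{prop} in case (a):} We first note that there is $\nu_0>0$ for which no points $y_0,\dots,y_l\in K\cap\Wl(y_0)$ satisfy
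\begin{equation}\label{nochain}
y_l\ne y_0,\qquad |y_{i+1}-y_i|\le\nu_0|y_l-y_0|\quad\text{for all }i .
\end{equation}
Otherwise, for arbitrarily small $\nu_0$ there is an arc of a leaf in which every subarc of relative length $C\nu_0$ meets $K$. Flow this arc until it has a prescribed length $\ell$. By bounded distortion along one-dimensional strong unstable leaves, the same property then holds with $C_\ell\nu_0$. Letting $\nu_0\to0$ gives an arc of length $\ell$ contained in $K$. Letting $\ell\to\infty$ and passing to a limit of the midpoints gives an entire leaf in $K$, contrary to the hypothesis.

Take neighbourhoods $V\Subset V'\subset V_1$ of $K$. Let $\Gamma_j$ be the set of initial points of chains of $j$ steps in $V'$ whose defects all have norm at most $1/2$; in particular $\Gamma_0=V'$. On $Z$ put
\[
d_j^+(z)=\begin{cases}1+h^{-1/2}\dist(z,\Gamma_j),&\dist(z,\Gamma_j)<h^{1/2-2\eta/3},\\ \infty,&\text{otherwise.}\end{cases}
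\]
Define $d_j^-$ in the same way from $F^{-1}$ and $E^s$. We claim that for $z\in B$ and $z'\in B'$,
\begin{equation}\label{rec}
\begin{split}
d^+_{j+1}(z)&\le C\big(\la x-x'/A\ra+d^+_j(z')/A\big),\\
d^-_{j+1}(z')&\le C\big(\la\xi'-\xi/A\ra+d^-_j(z)/A\big).
\end{split}
\end{equation}
By symmetry it suffices to prove the first inequality, and we may assume $d_j^+(z')<\infty$. Choose $y'\in\Gamma_j$ with $|y'-z'|\le\min(h^{1/2}d_j^+(z'),h^{1/2-2\eta/3})$. Put $w=\Pi_z(F^{-1}y'-z)$ and $y=\exp_zw$. By \eqref{coord},
\[
|y-z|\le|w|\le h^{1/2}(|x-x'/A|+1)+C|y'-z'|/A<h^{1/2-2\eta/3}.
\]
Thus $y\in V'$ and $|y'-Fy|\le C_Th^{1/2-2\eta/3}$, so $(y,y')$ is a step. Its defect is $O_T(h^{\alpha/4})$ by the choice of $w$. Hence $y\in\Gamma_{j+1}$, which proves \eqref{rec}.

Let $\Lambda'=\Lambda-\epsilon$, which we may assume positive. For large $T$ and small $V_1$ we have $J\ge e^{\Lambda'T}$, and likewise for $F^{-1}$. Put
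\[
N_0=\Big\lceil\frac{\log(1/h)}{2\Lambda'T}\Big\rceil .
\]

\begin{lemma}\label{por}
There is $\nu>0$, independent of $T$ and $\epsilon$, such that for $T$ large, $V'$ and $h$ small, and $j\ge N_0$, the closures of
\[
\Omega'_j=\{x'(z'):z'\in B',\ d_j^+(z')\le A^{1/4}\},\qquad \Omega_j=\{\xi(z):z\in B,\ d_j^-(z)\le A^{1/4}\}
\]
are $\nu$-porous on scales $A^{1/3}$ to $A$.
\end{lemma}

\begin{proof}
We treat $\Omega_j'$; the other case is symmetric. Fix $\nu$ small and $T$ large, and suppose the claim fails along a sequence with $h\to0$ and $V'$ shrinking to $K$. Then for some $\ell\in[A^{1/3},A]$ the set $\Omega'_j$ contains points $x'_0<\dots<x'_l$ with consecutive differences in $[\nu\ell,3\nu\ell]$ and $\ell/2\le x'_l-x'_0\le\ell$. For each $i$ choose a chain $(z^i_t)_{0\le t\le N_0}$ in $V'$, with defects at most $1/2$, starting within $h^{1/2}A^{1/4}$ of the corresponding point of $B'$. Since $A^{1/4}\ll\nu\ell$, the initial points are pairwise aligned, and $\su(z_0^i,z_0^{i'})$ is within a factor $2$ of $|x'_i-x'_{i'}|$.

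Put $G_t=J(z^0_0)\cdots J(z^0_{t-1})$. Let $t_1$ be the last time with $h^{1/2}\ell G_t\le r_1$, where $r_1=r_1(T)$ is small. Then $t_1<N_0$ and $t_1\to\infty$. We claim that for $t\le t_1$ every pair of chains is aligned and satisfies
\begin{equation}\label{ratio}
\tfrac12\le\frac{\su_t}{G_t\su_0}\le2 .
\end{equation}
As long as this holds, \eqref{cone} bounds the distances between the chains by $Ch^{1/2}\ell G_t+3h^{1/2-\eta'}\le r$, so Lemma \ref{pair}(i) applies. The errors in \eqref{dist}, together with those made in replacing $J(z^i_t)$ by $J(z^0_t)$, have sum at most
\[
\tfrac1{10}\sum_{t\ge0}8^{-t}+C_Tr_1^\alpha+C_TN_0h^{\alpha/4}<\tfrac15 .
\]
This proves the claim by induction.

At time $t_1$ we have $h^{1/2}\ell G_{t_1}\ge r_1/C_T$. Pass to a subsequence on which $l\le1/\nu$ is constant and $z^i_{t_1}\to y_i$. By Lemma \ref{pair}(ii), $y_i\in K\cap\Wl(y_0)$. By \eqref{cone} and \eqref{ratio}, $y_l\ne y_0$ and $|y_{i+1}-y_i|\le C\nu|y_l-y_0|$. For $\nu<\nu_0/C$ this is the configuration \eqref{nochain}, which is impossible.
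\end{proof}

Let $f\in L^2(Z)$ and $f_j=\bM_0^jf$. By \eqref{rec}, $f_j$ vanishes where $d_j^-=\infty$. On the remaining set use the weight $w_j=d_j^-/d^+_{N-j}$. Note that $w_0\le1\le w_N$.

Fix $j<N$ and a cube $B$. Let $\tau(z)=1$ if $\xi\in\overline{\Omega_j}$, and $\tau(z)=A^{-1/4}$ otherwise. Define $\tau'(z')$ in the same way from $x'$ and $\overline{\Omega'_{N-j-1}}$. For $z\in I_a$ and $z'\in I'_{a'}$, \eqref{rec} gives
\[
d^+_{N-j}(z)\le C\la a-a'\ra\tau'(z')d^+_{N-j-1}(z'),\qquad d^-_{j+1}(z')\le C\la a-a'\ra\tau(z)d_j^-(z).
\]
Thus the supremum of $w_{j+1}/\tau'$ on $I'_{a'}$ is at most $C\la a-a'\ra^2$ times the infimum of $\tau w_j$ on $I_a\cap\{d_j^-<\infty\}$. Consequently
\[
\|w_{j+1}\one_{I'_{a'}}\bM\one_{I_a}f_j\|\le C\la a-a'\ra^2\,\|\tau'\one_{I'_{a'}}\bM\one_{I_a}\tau\|\,\|\one_{I_a}w_jf_j\| .
\]
By \eqref{off}, the operator norm on the right is at most $C\la a-a'\ra^{-10}$. If $N_0\le j<N-N_0$, it is also at most $CA^{-\beta}$, by Lemma \ref{por} and \eqref{gain}. For these $j$ it is therefore at most $CA^{-\beta/2}\la a-a'\ra^{-5}$.

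We sum over $a,a'\in\Z^2$ by Schur's test, and over $B$ by the bounded overlap of the $B'$. This gives $\|w_{j+1}f_{j+1}\|\le C\|w_jf_j\|$ for all $j$, with an additional factor $e^{-\beta\Lambda'T/2}$ when $N_0\le j<N-N_0$. Hence
\[
\|\bM_0^N\|\le C^Ne^{-\beta\Lambda'T(N-2N_0)/2}\le C'C^Nh^{-\beta/2}e^{-\beta\Lambda'TN/2}.
\]
For large $T$ this is the proposition with $b=\beta\Lambda/2$, since $\kappa b=\beta/2$. \qed

\medskip
{\bf Proof of Proposition \ref{prop} in case (b):} Now $x,\xi,x',\xi'$ denote the integer parts of the coordinates. Define functions on $Z$ by $m_0^\pm=1$ and
\begin{align*}
m^+_{j+1}(z)&=J_B^{-1/2}\sum_{x'\in\Z^k}\la x-A^{-1}x'\ra^{-L}\,\bar m_j^+(x')\qquad(z\in B),\\
m^-_{j+1}(z')&=\max_{B:\,z'\in B'}J_B^{-1/2}\sum_{\xi\in\Z^k}\la\xi'-A^{-\top}\xi\ra^{-L}\,\bar m_j^-(\xi).
\end{align*}
Here $\bar m_j^+(x')$ is the maximum of $m_j^+$ over the points of $B'$ with the given $x'$, and $\bar m_j^-(\xi)$ is the maximum of $m_j^-$ over the points of $B$ with the given $\xi$. Empty maxima are zero. Each of these functions takes finitely many values. We claim that
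\begin{equation}\label{schur}
\|\bM_0^N\|^2\le C^N\max m_N^+\,\max m_N^- .
\end{equation}
By induction, $f_j=\bM_0^jf$ vanishes where $m_j^-=0$, and we omit such points. Let $G(a',a)$ be the right side of \eqref{cell}, and let $f_B=\one_{B'}\bM\one_Bf_j$. The Cauchy--Schwarz inequality gives
\[
\|\one_{S'_{a'}}f_B\|^2\le\Big(\sum_aG(a',a)\bar m_j^-(\xi)\Big)\sum_aG(a',a)\frac{\|\one_{S_a}f_j\|^2}{\bar m_j^-(\xi)} .
\]
The first factor is at most $Cm^-_{j+1}$ everywhere on $S'_{a'}$. Likewise $\sum_{a'}G(a',a)\bar m^+_{N-j-1}(x')\le Cm^+_{N-j}$ on $S_a$. Summing over $a'$ and $B$, we obtain
\[
\int|f_{j+1}|^2\frac{m^+_{N-j-1}}{m^-_{j+1}}\le C\int|f_j|^2\frac{m^+_{N-j}}{m^-_j},
\]
and \eqref{schur} follows. As $b=-\Pu$ and $\kappa b=k/2$, it remains to take $d\eta'\le\epsilon$ and prove
\begin{equation}\label{count}
\max m_N^\pm\le C'C^Nh^{-k/2-d\eta'}e^{NT(\Pu+\epsilon/2)} .
\end{equation}
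We treat $m^+$. The same argument applies to $m^-$ with $F^{-1}$ and $E^s$, up to changes in the constants.

Unfold the recursion, choosing a point at which each maximum is attained. This produces a finite rooted tree whose branches are chains $z_0,\dots,z_N$ in $V$, and in which the children of a vertex have distinct $x'$. By \eqref{coord},
\[
m_N^+(z_0)\le C^N\sum_{\text{branches}}\ \prod_{j<N}J(z_j)^{-1/2}\la e(z_j,z_{j+1})\ra^{-L}.
\]
Fix a grid of cubes of diameter $1$ in $\R^d$. Label each edge by the residue of $x'$ modulo $12$ and by the cube containing its defect. Since $L>d$, the factors $\la e\ra^{-L}$ are summable over the labels. So at a cost $C^N$ it suffices to bound $\sum\prod J(z_j)^{-1/2}$ over the branches with one prescribed sequence of labels.

By \eqref{coord}, two such branches are aligned at the time they split. Their defects always differ by at most $1$. By Lemma \ref{pair}(i), they remain aligned as long as they stay within distance $r$. Call a set of initial segments of length $j$ a {\it cluster} if its members are pairwise within distance $r$ at all times up to $j$.

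A cluster has at most $Ch^{-k/2-d\eta'}$ members. Indeed, by \eqref{cone} the endpoints are $h^{1/2}/C$-separated, so a ball of radius $4h^{1/2-\eta'}$ contains at most $Ch^{-d\eta'}$ of them. If two endpoints differ by $w$ with $|w|\ge4h^{1/2-\eta'}$, then $|\Pi_{z_*}w|\ge|w|/4$, where $z_*$ is any fixed endpoint and $r$ is small. Projecting to the $k$-plane $E^u_{z_*}$, we see that $Ch^{-k/2}$ such balls cover the endpoints.

We next follow the splitting of clusters. Take $r$ so small that $J$ varies by a factor at most $2$ over distance $r$. Choose $n_1$ such that
\[
\sum_{y\in S}J_{n_1T}(y)^{-1/2}\le e^{n_1T(\Pu+\epsilon/2)}
\]
for all $\rho\in K$ and all $(n_1T,r/4)$-separated sets $S\subset K\cap\Wl(\rho)$. Lemma \ref{pair}(ii) and compactness show the following. Given $\delta>0$, if $n_0$ is large and $V,h$ are small, then the endpoints of any cluster of length $j\ge n_0$ all lie within $\delta$ of a single set $K\cap\Wl(\rho)$. Let $S$ be a maximal separated subset of this set. For small $\delta$, every continuation of a member of the cluster by $n_1$ steps stays within $r/2$ of the orbit of some $y\in S$. The continuations therefore fall into clusters $\mathcal C_y$, $y\in S$, with
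\[
\sum_{y\in S}\ \max_{\mathcal C_y}\prod_{i=j}^{j+n_1-1}J(z_i)^{-1/2}\le\big(2e^{T(\Pu+\epsilon/2)}\big)^{n_1}.
\]
The first $n_0$ steps, and any final block of fewer than $n_1$ steps, multiply the number of clusters by at most $C'$. Iterating the last inequality and multiplying by the maximal size of a cluster gives \eqref{count}. \qed

\medskip
{\bf The resolvent with an absorbing potential:} Let $W\in C^\infty(X;[0,1])$ vanish on a large ball and equal $1$ near infinity. Fix $\gamma<b$ and $\epsilon<b-\gamma$. Suppose $u\in H^2(X)$ and
\[
(P-iW-\zeta)u=f,\qquad |\zeta-\tfrac12|\le C_0h,\qquad \Im\zeta\ge-\gamma h .
\]
Let $K^+\subset S^*X$ be the set of points with bounded backward orbit. Large spheres are strictly convex, so the part of $K^+$ over a large ball is compact and backward invariant, and its backward orbits tend uniformly to $K$. On it the function
\[
\Phi(\rho)=\sup_{j\ge0}(2-2^{-j})\dist(F^{-j}\rho,K)
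\]
is continuous, and $\Phi\circ F^{-1}<\Phi$ off $K$. For small $\delta$ we may thus choose $Q$ in Proposition \ref{prop} equal to the identity microlocally near $F^{-1}\{\Phi\le\delta\}$, with $\WF(Q)\cap K^+\subset\{\Phi<\delta\}$.

Elliptic estimates and propagation of singularities \cite[Appendix E]{DZ} give
\[
\|u\|\le C'\|Qu\|+C'h^{-1}\|f\|,\qquad \|Q_1u\|\le C'h^{-1}\|f\|+O(h^\infty)\|u\|
\]
for any compactly microlocalized $Q_1$ with $\WF(Q_1)\cap K^+=\emptyset$. By the choice of $Q$, the second bound also applies to $QU(T)(1-Q^2)u$. For small $V$ we have $QU(t)W=O(h^\infty)$ when $0\le t\le T$. Duhamel's formula then gives
\[
Qu=e^{iT\zeta/h}MQu+v,\qquad \|v\|\le C'h^{-1}\|f\|+O(h^\infty)\|u\| .
\]
Iterate this $N\sim C_1\log(1/h)$ times, with $C_1$ so large that $e^{\gamma NT}\|M^N\|\le1/2$. Since $\|Q\|\le1+O(h)$, we have $\|M^j\|\le2$ for $j\le N$. Interpolating with Proposition \ref{prop} gives
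\[
e^{\gamma jT}\|M^j\|\le C'h^{-\kappa'\gamma},\qquad \kappa'=\frac{\kappa b+\epsilon}{b-\epsilon}.
\]
As $P-iW-\zeta$ is Fredholm of index zero, we conclude that
\begin{equation}\label{cap}
\|(P-iW-\zeta)^{-1}\|\le C'h^{-1-\kappa'\gamma}\log(1/h).
\end{equation}

{\bf Removing the absorbing potential:} We use the gluing theorem of Datchev--Vasy \cite[Theorem 2.1]{DV}. It concerns models for the ends and for the interior which overlap in a region foliated by strictly convex spheres, and whose cutoff resolvents have polynomial bounds $a_0$ and $a_1$. The model resolvents must be semiclassically outgoing in the overlap: they create no wavefront set at a point whose backward orbit misses the wavefront set of the source and, for the interior model, misses the interior region. The conclusion is that the cutoff resolvent of $P$ continues to the same $\zeta$, with norm $O(h^2a_0^2a_1)$.

Our interior model is $P-iW$. It is outgoing by \eqref{cap} and propagation of singularities. For each end, join $g$ to the Euclidean metric across a large dyadic annulus. This gives a nontrapping metric on $\R^n$, whose cutoff resolvent is $O(h^{-1})$ for $|\zeta-\frac12|\le C_0h$ and any $C_0$ \cite{Ma,NSZ}. To see that it is outgoing, first let $\Im\zeta\ge h$ and write the resolvent as a time integral of the propagator. Times beyond $\log^2(1/h)$ contribute $O(h^\infty)$. Up to that time Egorov's theorem applies, since the derivatives of the nontrapping flow grow polynomially. The two-constants theorem extends the resulting $O(h^\infty)$ bounds to all $\zeta$ in question.

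Hence $\chi(P-\zeta)^{-1}\chi$ obeys the bound \eqref{cap} for $-\gamma h\le\Im\zeta\le0$. Take $h=1/\Re\lambda$ and $\zeta=(h\lambda)^2/2$, so that $\Im\zeta=h\Im\lambda$, and use $R(-\bar\lambda)=R(\lambda)^*$ for negative $\Re\lambda$. The poles do not depend on a large cutoff $\chi$, and $\kappa'\to\kappa$ as $\epsilon\to0$. This proves Theorem \ref{res}. \qed

\section{Proof of Theorem \ref{main}}
Theorem \ref{res} and the holomorphy of $R(\lambda)$ near $\R$ imply $\gamma_0>0$. We show that in both cases
\begin{equation}\label{lower}
\gamma(s)\ge\min(\gamma_0,b,s/\kappa),
\end{equation}
and that $\gamma(s)\le\Lambda s$ when $k=1$. This proves the theorem, with $s_0=\min(\gamma_0,b)/\Lambda$.

\medskip
{\bf Decay:} Let $\gamma>0$ be smaller than the right side of \eqref{lower}. Choose $\vartheta\in C^\infty(\R)$ equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. Then $v=\vartheta u$ solves
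\[
(\partial_t^2-\Delta)v=G:=\vartheta''u+2\vartheta'\partial_tu .
\]
The function $G$ is smooth and supported in a fixed compact set. By the spectral theorem,
\[
\|G\|^2_{H^s(\R;L^2)}\le C\mathcal N,\qquad \mathcal N:=\|u_0\|_{H^{1+s}}^2+\|u_1\|_{H^s}^2 .
\]
With $\hat v(\lambda)=\int e^{i\lambda t}v\,dt$, we have $\hat v=R(\lambda)\hat G$ for $\Im\lambda>0$. The cutoff resolvent is polynomially bounded in $-\gamma\le\Im\lambda\le1$. This follows from Theorem \ref{res}, the self-adjoint bound in the upper half-plane, and the subharmonicity of $\log\|\chi R\chi\|$. We may therefore move the contour in the inversion formula to $\Im\lambda=-\gamma$. On this line Theorem \ref{res} and elliptic regularity give, for any cutoff $\chi_1$,
\[
\|\chi_1R(\lambda)\chi_1\|_{L^2\to H^1}+\|\lambda\chi_1R(\lambda)\chi_1\|_{L^2\to L^2}\le C\la\lambda\ra^s .
\]
Take $\chi_1=1$ near the spatial supports of $\chi$ and $G$. Plancherel's theorem yields
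\[
\int_1^\infty e^{2\gamma t}E_{\chi_1}(t)\,dt\le C\mathcal N .
\]
The energy inequality for $\chi u$ gives $E_\chi(t)\le C\int_{t-1}^tE_{\chi_1}$. So \eqref{decay} holds for $t\ge2$, and for $t\le2$ it is the usual energy estimate. This proves \eqref{lower}.

\medskip
{\bf Optimality:} Let $k=1$, and let $\tilde\varphi^t$ be the Hamilton flow of $|\xi|_g$. It is homogeneous and equals $\varphi^t$ on $S^*X$. By domination, $d\tilde\varphi^t(\rho)$ has norm at most $CJ_t(\rho)$ for $\rho\in K$ and $t\ge0$. The same is true of its inverse, since it is symplectic. Fix a small $\epsilon>0$, and $T$ with $2C\le e^{\epsilon T}$.

The function $\min_K\log J_t$ is superadditive in $t$. So for each $N$ there is $\rho\in K$ with $J_{NT}(\rho)\le e^{\Lambda NT}$. Put $\rho_j=\varphi^{jT}\rho$ and $L_j=2CJ_T(\rho_j)$, and define $h$ by
\[
h^{-1+4\epsilon}=e^{(\Lambda+\epsilon)NT}.
\]
Then $L_0\cdots L_{N-1}\le h^{-1+4\epsilon}$. Choose $j_0$ so that the products over $j<j_0$ and over $j\ge j_0$ are both at most $C_Th^{-1/2+2\epsilon}$. Let $v$ be a normalized coherent state at $\rho_{j_0}$, and set
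\[
u(t)=e^{-i(t-j_0T)\sqrt{-\Delta}}v .
\]
Up to $O(h^\infty)$, the state $v$ is microlocalized in a ball of radius $h^{1/2-\epsilon}$. Apply Egorov's theorem for time $\pm T$ in the class $S_{1/2-\epsilon}$, once for each step. Each application multiplies the radius by at most $L_j$. Thus $u(jT)$ is microlocalized within $C_Th^\epsilon$ of $\rho_j$ for $0\le j\le N$.

Take $\chi=1$ near the projection of $K$. Multiplying the data at $t=0$ by $\chi$ changes them by $O(h^\infty)$. We obtain a solution with $E_\chi(NT)\ge h^{-2}/C$ and $\mathcal N\le Ch^{-2-2s}$. So \eqref{decay} forces $e^{\gamma NT}\le Ch^{-s}$. Letting $N\to\infty$ and then $\epsilon\to0$ gives $\gamma\le\Lambda s$. \qed

\section{Proof of Theorem \ref{ex}}
All three examples come from one construction. Let $g_1$ be a metric on $\mathbb S^{n-1}$, and let $H\ge0$ be a smooth symmetric $2$-tensor. Let $\psi$ vanish to infinite order at $r=1$, with $\psi'>0$ elsewhere. For $r$ near $1$ put
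\[
g_r=g_1+(r-1)H+\psi(r)g_1 .
\]
Extend this family to $r>0$ so that $\partial_rg_r>0$ for $r\ne1$, and so that $g_r$ is $r^2$ times the round metric for small and for large $r$. Then $g=dr^2+g_r$ is a metric on $\R^n$ which is Euclidean outside a compact set. Along a geodesic $(r(t),\omega(t))$ we have
\[
\ddot r=\tfrac12\partial_rg_r(\dot\omega,\dot\omega)\ge0 .
\]
A bounded convex function on $\R$ is constant. Hence the trapped geodesics are exactly the geodesics of $g_1$ in $\{r=1\}$ along which $H(\dot\omega,\dot\omega)=0$.

Let $Y$ be a compact surface embedded in $\mathbb S^{n-1}$ with trivial normal bundle. Choose $g_1$ to be a product $g_Y+|dy|^2$ near $Y$, where $y\in\R^{n-3}$. Let $H_0$ be a multiple of $g_1$ which is positive off $Y$ and vanishes to infinite order on $Y$. If $H=H_0$, the trapped geodesics are the complete geodesics of $Y$. Along them $g$ agrees to infinite order with the product $dr^2+|dy|^2+g_Y$. So if $Y$ has curvature $-1$, then $K$ is partially hyperbolic of rank one and is not hyperbolic.

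\medskip
{\bf Example (i):} Let $Y$ be a hyperbolic pair of pants with geodesic boundary. It embeds in $\mathbb S^2$, and the dimension $\delta$ of its limit set takes every value in $(0,1)$ as the boundary lengths vary. The set $K$ is transversally a Cantor set, so it contains no leaf. The entropy along the leaves is $\delta$ and $J_t\asymp e^t$. Hence $\Pu=\delta-\frac12$.

\medskip
{\bf Example (ii):} Let $Y$ be a closed orientable hyperbolic surface, and let $-\Delta_Y\phi=\lambda^2\phi$. Put $v=\phi\,\chi_0(\lambda^{1/3}(r-1,y))$, where $\chi_0$ is a fixed nonzero cutoff. As $\lambda\to\infty$,
\begin{equation}\label{quasi}
\|(\Delta+\lambda^2)v\|\le C\lambda^{2/3}\|v\| .
\end{equation}
By the energy inequality, the solution with data $(v,-i\lambda v)$ satisfies
\[
\|\partial_t(u-e^{-i\lambda t}v)\|\le Ct\lambda^{2/3}\|v\| .
\]
So $E_\chi(t)\ge\lambda^2\|v\|^2/8$ at a time $t=c\lambda^{1/3}$, if $\chi=1$ near $\{r=1\}$. Since $\mathcal N\le C\lambda^{2+2s}\|v\|^2$, the estimate \eqref{decay} fails for all $\gamma,s>0$.

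\medskip
{\bf Example (iii):} Let $Y=(\R/2\pi\Z)^2$ with $g_Y=d\sigma^2+f(\sigma)^2d\vartheta^2$, where $f(0)=f''(0)=1$ and $f>1$ for $\sigma\ne0$. Put $q_0=(1-f^{-2})^{1/2}$. Let $a(\sigma)$ vanish to infinite order at $0$ and be positive elsewhere. The form
\[
\varpi=a(d\sigma-f^2q_0\,d\vartheta)
\]
is smooth, and its dual vector field is $\Xi=a(\partial_\sigma-q_0\partial_\vartheta)$. Extend $\varpi$ to the sphere, independently of $y$ near $Y$, and take $H=H_0+\varpi^2$.

The trapped geodesics are now the closed geodesic $\{\sigma=0\}$ and the geodesics with covectors $\pm(q_0\,d\sigma+d\vartheta)$, which are homoclinic to it. Every invariant measure is therefore carried by the two orientations of the closed geodesic. It has zero entropy, and it has a Lyapunov exponent $1$ because $Y$ has curvature $-1$ there.

For a large integer $m$ put $q=(q_0^2+I)^{1/2}$, choosing $I\in[m^{-1/2},2m^{-1/2}]$ so that $m\int_0^{2\pi}q\,d\sigma\in2\pi\Z$. Let $\lambda^2=m^2(1+I)$ and
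\[
\phi=(fq)^{-1/2}\exp\Big(im\vartheta+im\int_0^\sigma q\Big),\qquad v=\phi\,\chi_0(\lambda^{1/3}(r-1,y)).
\]
Since $q'=O(1)$ and $q''=O(1/q)$, we have
\[
|(\Delta_Y+\lambda^2)\phi|\le Cq^{-2}|\phi|\le Cm^{1/2}|\phi| .
\]
Because $a$ is flat at $0$, the function $a(q-q_0)=aI/(q+q_0)$ is $O(I)$ in $C^1$, and $aq'/q$ is bounded in $C^1$. Hence $|\Xi^2\phi|\le Cm|\phi|$. Up to terms vanishing to infinite order at $(r,y)=(1,0)$,
\[
\Delta=\partial_r^2+\Delta_y+\Delta_Y+O(r-1)\,\Xi^2+O(r-1)\,\partial_{\sigma,\vartheta}+O(1)\,\partial_r .
\]
As $|r-1|\le C\lambda^{-1/3}$ on the support of $v$, we obtain \eqref{quasi} again, and we conclude as in (ii). \qed

\begin{thebibliography}{HWZ}
\bibitem[BD]{BD} J. Bourgain and S. Dyatlov, Spectral gaps without the pressure condition, {\it Ann. of Math.} {\bf 187} (2018).
\bibitem[Bu]{Bu} N. Burq, D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel, {\it Acta Math.} {\bf 180} (1998).
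\bibitem[Ch]{Ch} H. Christianson, Applications of cutoff resolvent estimates to the wave equation, {\it Math. Res. Lett.} {\bf 16} (2009).
\bibitem[Co]{Co} A. Cohen, Fractal uncertainty in higher dimensions, {\it Ann. of Math.} {\bf 202} (2025).
\bibitem[CP]{CP} Y. Colin de Verdi\`ere and B. Parisse, \'Equilibre instable en r\'egime semi-classique I, {\it Comm. Partial Differential Equations} {\bf 19} (1994).
\bibitem[CR]{CR} M. Combescure and D. Robert, Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow, {\it Asymptot. Anal.} {\bf 14} (1997).
\bibitem[Cu]{Cu} T. Cunningham, Microlocal analysis and spectral gap for complex hyperbolic manifolds, arXiv:2609.28853.
\bibitem[DV]{DV} K. Datchev and A. Vasy, Gluing semiclassical resolvent estimates via propagation of singularities, {\it Int. Math. Res. Not.} (2012).
\bibitem[DJ]{DJ} S. Dyatlov and M. J\'ez\'equel, Semiclassical measures for higher-dimensional quantum cat maps, {\it Ann. Henri Poincar\'e} {\bf 25} (2024).
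\bibitem[DJN]{DJN} S. Dyatlov, L. Jin and S. Nonnenmacher, Control of eigenfunctions on surfaces of variable curvature, {\it J. Amer. Math. Soc.} {\bf 35} (2022).
\bibitem[DW]{DW} S. Dyatlov and A. Waters, Lower resolvent bounds and Lyapunov exponents, {\it Appl. Math. Res. Express} (2016).
\bibitem[DZa]{DZa} S. Dyatlov and J. Zahl, Spectral gaps, additive energy, and a fractal uncertainty principle, {\it Geom. Funct. Anal.} {\bf 26} (2016).
\bibitem[DZ]{DZ} S. Dyatlov and M. Zworski, {\it Mathematical Theory of Scattering Resonances}, Amer. Math. Soc., 2019.
\bibitem[FT]{FT} F. Faure and M. Tsujii, Prequantum transfer operator for symplectic Anosov diffeomorphism, {\it Ast\'erisque} {\bf 375} (2015).
\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, {\it Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem[HWZ]{HWZ} H. Hu, W. Wu and Y. Zhu, Unstable pressure and u-equilibrium states for partially hyperbolic diffeomorphisms, arXiv:1710.02816.
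\bibitem[Ik]{Ik} M. Ikawa, Decay of solutions of the wave equation in the exterior of several convex bodies, {\it Ann. Inst. Fourier} {\bf 38} (1988).
\bibitem[JZZ]{JZZ} L. Jin, A. Zhang and H. Zhang, Quantitative FUP and spectral gap for quasi-Fuchsian group, arXiv:2601.19663.
\bibitem[Ma]{Ma} A. Martinez, Resonance free domains for non globally analytic potentials, {\it Ann. Henri Poincar\'e} {\bf 3} (2002).
\bibitem[NSZ]{NSZ} S. Nakamura, P. Stefanov and M. Zworski, Resonance expansions of propagators in the presence of potential barriers, {\it J. Funct. Anal.} {\bf 205} (2003).
\bibitem[NZ1]{NZ1} S. Nonnenmacher and M. Zworski, Quantum decay rates in chaotic scattering, {\it Acta Math.} {\bf 203} (2009).
\bibitem[NZ2]{NZ2} S. Nonnenmacher and M. Zworski, Semiclassical resolvent estimates in chaotic scattering, {\it Appl. Math. Res. Express} (2009).
\bibitem[NZ3]{NZ3} S. Nonnenmacher and M. Zworski, Decay of correlations for normally hyperbolic trapping, {\it Invent. Math.} {\bf 200} (2015).
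\bibitem[PU]{PU} T. Paul and A. Uribe, The semi-classical trace formula and propagation of wave packets, {\it J. Funct. Anal.} {\bf 132} (1995).
\bibitem[SZ]{SZ} J. Sj\"ostrand and M. Zworski, Fractal upper bounds on the density of semiclassical resonances, {\it Duke Math. J.} {\bf 137} (2007).
\bibitem[Ta]{Ta} Z. Tao, Spectral gap for surfaces of infinite volume with negative curvature, arXiv:2403.19550.
\bibitem[Va]{Va} L. Vacossin, Spectral gap for obstacle scattering in dimension 2, {\it Anal. PDE} {\bf 17} (2024).
\bibitem[WZ]{WZ} J. Wunsch and M. Zworski, Resolvent estimates for normally hyperbolic trapped sets, {\it Ann. Henri Poincar\'e} {\bf 12} (2011).
\bibitem[Zw]{Zw} M. Zworski, Mathematical study of scattering resonances, {\it Bull. Math. Sci.} {\bf 7} (2017).
\end{thebibliography}
\end{document}
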